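# Global well-posedness of the 2D Euler equations under a coarse-grained Yudovich condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_N$ denote smoothing at scale $2^{-N}$. We prove that the 2D Euler equations are globally well posed for bounded initial velocities whose vorticity satisfies $\|S_N\omega_0\|_\infty=O(\log N)$, and that this bound propagates without loss. Other Osgood growth rates are also allowed. The vorticity may be a singular measure, or a distribution that is not a measure. As a corollary, the local solutions that Vishik constructed in 1999 in the endpoint space $B_{\log}$ are global. We also prove local well-posedness in a space containing the singularity $(\log\log\frac1{|x|})^2$, which violates Yudovich's condition.

## 1. Introduction

We consider
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla P=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0\tag{E}$$
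on $\mathbb R^2$, with vorticity $\omega=\operatorname{curl}u$.

Fix a radial Schwartz function $\chi$ with $\hat\chi=1$ for $|\xi|\le\frac12$ and $\hat\chi=0$ for $|\xi|\ge1$. For $s\in\mathbb R$ put $\chi_s=4^s\chi(2^s\cdot)$ and $S_sf=\chi_s*f$. Let $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. We write $\mathcal K$ for the Biot–Savart kernel.

### 1.1 Previous results

Yudovich [Y1, Y2] proved global well-posedness for bounded vorticity, and later for vorticity with $\|\omega_0\|_{L^p}\le\Gamma(p)$, where
$$\int_1^\infty\frac{ds}{s\,\Gamma(s)}=\infty.\tag{O}$$
The model case is $\Gamma=\log$. For versions without decay, see [Se, T, CS].

Vishik [V2] introduced the spaces
$$B_\Gamma=\Big\{f:\ \sum_{j\le N}\|\Delta_jf\|_\infty=O(\Gamma(N))\Big\},$$
whose elements need not belong to all $L^p$. For $\omega_0\in B_\Gamma\cap L^{p_0}\cap L^{p_1}$ with $1<p_0<2<p_1<\infty$, he proved existence and uniqueness

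- for short time if $\Gamma(N)=O(\log N)$;
- for all time if $\Gamma(N)=O(\log^{1/2}N)$.

Cozzi and Kelliher [CK] obtained global solutions for $\Gamma(N)=O(\log^aN)$ with $a<1$. To my knowledge, global existence at the endpoint $\Gamma=\log$ has remained open. Moreover, Vishik's solutions are only shown to lie in the much larger space $B_{N\Gamma(N)}$. The gap between the local and global results, and this loss, are discussed in [BH]. Global results in logarithmic BMO spaces, which admit $\log\log$ singularities, are proved in [BK, BH, CMZ].

There are larger *conditional* uniqueness classes [V2, DM, IKKL], in which the solutions are assumed to remain. They include BMO, where the equations are strongly ill posed [SK]. Uniqueness fails for vorticity in $\bigcap_{p<\infty}L^p$ [Ch, Coi, HQSZ]. Well-posedness beyond (O) is known for special geometries, such as certain symmetric singularities [EMS] and stationary arrays of neutral vortices [HQSZ].

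### 1.2 New results

Throughout, $\Gamma:[0,\infty)\to[1,\infty)$ is nondecreasing and
$$\Gamma(s)\le C_\Gamma(1+s)^\theta\quad\text{for some }\theta\in(0,\tfrac14).\tag{G}$$
Let $Y_\Gamma$ be the space of divergence-free fields with
$$\|u\|_\Gamma:=\|u\|_\infty+\sup_{N\in\mathbb N_0}\frac{\|S_N\operatorname{curl}u\|_\infty}{\Gamma(N)}<\infty .$$
Only signed local averages of the vorticity enter this norm. No decay is required, so periodic data are included.

A *bounded solution* on $[0,T]$ is a bounded distributional solution $v$ of (E), weak-* continuous in time, whose pressure is
$$P=(-\Delta)^{-1}\partial_i\partial_j(v_iv_j)\in \mathrm{BMO}.$$
This standard normalization excludes accelerating frames. Following [DR], we call $v$ *dissipative* if, for all $t$ and all $0\le\phi\in C_c^\infty(\mathbb R^2)$,
$$\int\phi|v(t)|^2\le\int\phi|u_0|^2+\int_0^t\!\!\int(|v|^2+2P)\,v\cdot\nabla\phi .\tag{1}$$
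Nothing is assumed about the vorticity of $v$.

**Theorem 1.** *Assume* (G). *Let $u_0\in Y_\Gamma$ with $\|u_0\|_\Gamma\le A$, and put $\kappa=2/(1-4\theta)$.*

(i) *There is a global solution $u$, belonging to $L^\infty(0,T;C^\alpha)$ for all $T<\infty$ and $\alpha<1$, which satisfies* (1) *with equality. For all $N\in\mathbb N_0$ and $t\ge0$,*
$$\|S_N\omega(t)\|_\infty\le CA\,\Gamma\big(N^2+C(1+At)^\kappa\big),\tag{2}$$
*where $C$ depends only on $\Gamma$ and $\theta$.*

(ii) *If* (O) *holds, then on every $[0,T]$, $u$ is the only dissipative bounded solution with datum $u_0$. On bounded subsets of $Y_\Gamma$, the map $u_0\mapsto u$ is continuous for locally uniform convergence.*

(iii) *If $\Gamma(s^2)\le C\Gamma(s)$, then $Y_\Gamma$ is propagated without loss:*
$$\|S_N\omega(t)\|_\infty\le CA\big(\Gamma(N)+\Gamma(At)\big).$$

All three parts apply when $\Gamma(s)$ grows like $\log s$, like $\log s\,\log\log s$, and so on.

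The space $Y_\Gamma$ contains both Yudovich's and Vishik's data. Indeed, $\|S_Nf\|_\infty\le C\|f\|_{L^N}$ by Bernstein's inequality, and $\|S_Nf\|_\infty\le\sum_{j\le N}\|\Delta_jf\|_\infty$.

**Corollary 2 (Vishik's endpoint).** *Let $\Gamma(s)=\log(e+s)$, or more generally let $\Gamma$ satisfy* (O) *and $\Gamma(s^2)\le C\Gamma(s)$. Let $\omega_0\in B_\Gamma\cap L^{p_0}\cap L^{p_1}$ with $1<p_0<2<p_1<\infty$. Then the equation*
$$\partial_t\omega+\operatorname{div}\big((\mathcal K*\omega)\,\omega\big)=0$$
*has a global solution with datum $\omega_0$ and*
$$\omega\in L^\infty\big([0,\infty);L^{p_0}\cap L^{p_1}\big)\cap L^\infty_{\rm loc}\big([0,\infty);B_{(N+2)\Gamma(N)}\big).$$
*It is unique among all weak solutions in $L^\infty(0,T;L^{p_0}\cap L^{p_1})$.*

For short times we can go past (O).

**Theorem 3.** *There are absolute constants $c,C>0$ with the following property. Let $u_0$ be divergence free, with $\|u_0\|_\infty\le A$ and*
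$$\sum_{N\le j\le2N}\|\Delta_j\omega_0\|_\infty\le A\log(N+2)\qquad(N\in\mathbb N_0).\tag{3}$$
*Then* (E) *has exactly one dissipative bounded solution on $[0,c/A]$. On this interval it satisfies*
$$\sum_{j\le N}\|\Delta_j\omega(t)\|_\infty\le CA\sqrt{N+2}\,\log(N+2).$$

Condition (3) holds in $B_{\log}$, and it allows $\sum_{j\le N}\|\Delta_j\omega_0\|_\infty$ to grow like $\log^2N$. Theorem 3 therefore improves both the hypothesis and the conclusion of Vishik's local theorem.

We do not claim that (O) is necessary in Theorem 1(ii), or that uniqueness in Theorem 3 persists for all time.

### 1.3 Examples

Fix a smooth cutoff $0\le\zeta\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Let $N_k=2^{k^2}$.

**(a) Endpoint data.** Take
$$\omega_0=\sum_kk\,\zeta\big(k^3(x-y_k)\big)\cos(2^{N_k}x_1),$$
with the points $y_k$ chosen so that the supports are disjoint. Then $\omega_0\in L^p$ exactly for $p<5$. Up to errors summable in $C^1$, the $k$-th term has frequencies comparable to $2^{N_k}$. Hence $\sum_{j\le N}\|\Delta_j\omega_0\|_\infty\asymp\log N$. Corollary 2 applies, while the global theorems of [Y2, V2, CK] do not.

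**(b) Singular measures.** Theorem 1 with $\Gamma=\log(e+\cdot)$ applies to $u_0=\mathcal K*\mu$ whenever $\mu$ is a compactly supported signed measure with
$$|\mu|(B(x,2^{-N}))\le C4^{-N}\log(N+2).$$
Such a measure can be singular. Let $\nu$ be the law of $\sum_{m\ge1}\varepsilon_m2^{-m}$, where the binary digits are independent and fair, except that $\varepsilon_m=0$ when $m=2^{2^k}$, $k\ge1$. The support of $\nu$ is Lebesgue null, and a dyadic interval of length $2^{-N}$ has mass at most $2^{-N}\log_2N$ for $N\ge2$. So $\mu=\nu\otimes dx_2|_{[0,1]}$ qualifies.

**(c) Distributions.** The periodic vorticity $\sum_kk\cos(2^{N_k}x_{i_k})$, with arbitrary $i_k\in\{1,2\}$, has its velocity in $Y_{\log}$. Its Fourier coefficients are unbounded, so it is not a measure.

**(d) Beyond (O).** Let $\omega_*$ be compactly supported, smooth away from $0$, and equal to $(\log\log\frac1{|x|})^2$ near $0$. Then $\|\omega_*\|_{L^p}\gtrsim\log^2p$.

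For large $j$ we have $|\nabla\omega_*(x)|\le C\frac{\log j}{j|x|}$ on $|x|\le2^{-j/2}$, and $|\nabla\omega_*|\le C2^{j/2}$ elsewhere. Therefore
$$\|\Delta_j\omega_*\|_\infty\le C\sup_x\,2^j\!\int\frac{|\nabla\omega_*(y)|\,dy}{(1+2^j|x-y|)^4}\le C\frac{\log j}{j},$$
and (3) holds. The same argument covers $\sum_ic_i\,\omega_*\circ\Psi_i$, where $\sum|c_i|<\infty$ and the $\Psi_i$ are uniformly bi-Lipschitz homeomorphisms of the plane. No symmetry or separation is needed.

### 1.4 Method

Radke [R] proves global well-posedness for a logarithmically regularized Euler equation by using an idea of Vishik [V1], developed further in [HK]. Each block $\Delta_q\omega_0$ is transported separately. Its sup norm is conserved, and the number of dyadic levels over which it spreads is only *linear* in $\int\|\nabla u\|_\infty\,dt$.

We apply this idea to the unregularized equation, where that integral may be infinite. Two observations make this possible.

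First, the block $q$ only feels the velocity truncated at a level comparable to $q$. This gives Theorem 3.

Second, the spreading can be measured along individual trajectories, in $L^p$, by the method of Crippa and De Lellis [CDL]. (See [BN] for the use of large $p$ in that method.) Taking $p=\sqrt q$ shows that the block $q$ contributes almost nothing to levels $N\le\sqrt q$, even in the sup norm. The remaining blocks, $q\le N^2$, are transported together and bounded by the maximum principle. This gives (2). Finally, the substitution $N\mapsto N^2$ preserves (O).

## 2. Preliminaries

For $j\in\mathbb Z$ let $\dot\Delta_j=S_j-S_{j-1}$. For a bounded divergence-free field $u$, Bernstein's inequalities give
$$2^j\|\dot\Delta_ju\|_\infty+\|\nabla\dot\Delta_ju\|_\infty\le C\|\dot\Delta_j\omega\|_\infty.\tag{4}$$

For a bounded matrix field $F$, put
$$\Pi(F)=(-\Delta)^{-1}\partial_i\partial_jF_{ij},\qquad \mathcal Q(F)=\operatorname{div}F+\nabla\Pi(F).$$
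Bounded solutions satisfy $\partial_tu+\mathcal Q(u\otimes u)=0$. With $\|f\|_{\rm ul}=\sup_y\|f\|_{L^2(B(y,1))}$, we have the standard bounds
$$\|S_s\mathcal Q(F)\|_\infty\le C2^s\|F\|_\infty,\qquad \inf_{c\in\mathbb R}\|\Pi(F)-c\|_{L^2(B(y,2))}\le C\|F\|_{\rm ul}.\tag{5}$$
The first follows by scaling, because the kernel of $S_0\mathcal Q$ is $O((1+|x|)^{-3})$. For the second, use $L^2$ boundedness for the part of $F$ in $B(y,4)$. For the rest, use that the gradient of the kernel of $\Pi$ is $O(|x|^{-3})$.

We use the following existence theorem.

**Serfati's theorem** ([Se]; see [AKLN] for a detailed proof and [Cob, §5.2] for the form of the pressure). *If $u_0$ is divergence free and $u_0,\omega_0\in L^\infty$, then* (E) *has a global continuous solution which is a bounded solution on each $[0,T]$. Its velocity is log-Lipschitz in space, its flow $X_t$ consists of measure-preserving homeomorphisms, and $\omega(t)=\omega_0\circ X_t^{-1}$.*

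We call such a solution *regular* if, in addition, $\hat u_0$ has compact support. The vorticity of a regular solution is Hölder continuous in space, uniformly on bounded time intervals, because $\omega_0$ is Lipschitz and $X_t^{-1}$ is Hölder.

**Lemma 4.** *Let $u$ be a regular solution with $\|S_j\omega(t)\|_\infty\le\Omega(1+j)^{1/2}$ for all $j\in\mathbb N_0$ and $t\le T$. Then, for $t\le T$ and $q\in\mathbb N_0$,*
$$\|u(t)-S_qu(t)\|_\infty\le C\Omega(1+q)^{1/2}2^{-q},\qquad \|u(t)\|_\infty\le C(\|u_0\|_\infty+\Omega)e^{C\Omega t}.$$

*Proof.* The first bound follows by summing (4) over $j>q$.

The second is a form of Serfati's estimate. Since $S_j=S_jS_0$ for $j\le-1$, we have $\|\dot\Delta_j\omega\|_\infty\le C\Omega$ for $j\le0$. Thus (4) gives $\|u-S_{-k}u\|_\infty\le C\Omega2^k$ for $k\in\mathbb N_0$.

Put $I(t)=\int_0^t\|u\|_\infty^2$. The equation and (5) give
$$\|S_{-k}u(t)\|_\infty\le C\|u_0\|_\infty+C2^{-k}I(t).$$
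Choosing $2^k\asymp1+(I(t)/\Omega)^{1/2}$, we obtain
$$\|u(t)\|_\infty^2\le C(\|u_0\|_\infty+\Omega)^2+C\Omega I(t).$$
Grönwall's lemma finishes the proof. ∎

## 3. High blocks do not reach coarse scales

**Lemma 5.** *There are absolute constants $c_0,C>0$ with the following property. Let $u$ be a regular solution, let $T\ge1$, and let $q\ge4$ be an integer. Suppose that on $[0,T]$:*

(a) $T\|u\|_\infty\le2^{\sqrt q}$;

(b) $T\|u-S_qu\|_\infty\le2^{-q/2}$;

(c) $T(1+\|S_q\omega\|_\infty)\le c_0\sqrt q$.

*Then, for bounded $f$, $t\le T$ and $0\le N\le\sqrt q$,*
$$\big\|S_N\big((\Delta_qf)\circ X_t^{-1}\big)\big\|_\infty\le C\,2^{-\sqrt q}\,\|\Delta_qf\|_\infty.$$

*Proof.* Put $p=\sqrt q\ge2$, $\delta=2^{-q/2}$ and $R=4\cdot2^p$. Fix $t\le T$ and a unit ball $B=B(x_0,1)$.

**Step 1: few pairs of nearby trajectories separate.** Fix $h$ with $|h|\le\delta$, and let
$$D=\{a:\ X_t(a)\in B\ \text{ or }\ X_t(a+h)\in B\}.$$
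Then $|D|\le2\pi$. By (a), for $a\in D$ and $s\le t$, both $X_s(a)$ and $X_s(a+h)$ lie in $B(x_0,R)$.

Let $g_s=\zeta((\cdot-x_0)/R)\,S_qu(s)$. Since $\|u\|_\infty\le R$,
$$|\operatorname{curl}g_s|+|\operatorname{div}g_s|\le C(1+\|S_q\omega(s)\|_\infty).$$
The support of $g_s$ has measure at most $4\pi R^2$, and $(4\pi R^2)^{1/p}\le C$.

Let $m_s$ be the Hardy–Littlewood maximal function of $|\nabla g_s|$. For $p\ge2$, the maximal operator is bounded on $L^p$ uniformly in $p$, and the Calderón–Zygmund constant is $O(p)$. Hence (c) gives
$$\|m_s\|_{L^p}\le Cp\,(1+\|S_q\omega(s)\|_\infty)\le Cc_0\,q/T.\tag{6}$$
We also have the standard pointwise inequality
$$|g_s(x)-g_s(y)|\le C|x-y|\,(m_s(x)+m_s(y)).$$

Define
$$G_s(a)=\log\Big(1+\frac{|X_s(a+h)-X_s(a)|}{\delta}\Big),$$
so that $G_0\le\log2$. By (b), $|u(s)-g_s|\le\delta/T$ on $B(x_0,R)$. So for $a\in D$ and almost every $s\le t$,
$$\partial_sG_s(a)\le C\big(m_s(X_s(a))+m_s(X_s(a+h))\big)+\frac2T.$$
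Integrate in $s$, and use Minkowski's inequality, measure preservation and (6). Since $c_0q\ge1$ by (c), we get
$$\|G_t\|_{L^p(D)}\le C+Cc_0q\le C_1c_0q,$$
with $C_1$ absolute.

On the set
$$E=\{a\in D:\ |X_t(a+h)-X_t(a)|>2^{-q/4}\}$$
we have $G_t>\frac q4\log2$. Choose $c_0=(\log2)/(64C_1)$. Chebyshev's inequality then gives $|E|\le16^{-p}$.

**Step 2: transported test functions.** Let $\phi\in C_c^1(B)$ and $\psi=\phi\circ X_t$. For $|h|\le\delta$, the difference $\psi(\cdot+h)-\psi$ vanishes outside $D$. Splitting $D$ into $E$ and $D\setminus E$ yields
$$\|\psi(\cdot+h)-\psi\|_{L^1}\le C\big(16^{-p}+2^{-q/4}\big)\|\phi\|_{C^1}\le C\,16^{-p}\|\phi\|_{C^1}.$$
For arbitrary $h$, the left side is at most $2\pi\|\phi\|_\infty$.

The operator $\tilde\Delta_q=S_{q+1}-S_{q-2}$ satisfies $\tilde\Delta_q\Delta_q=\Delta_q$. Its kernel $k_q$ is even, has integral zero, and obeys
$$\|k_q\|_{L^1}\le C,\qquad\int_{|h|>\delta}|k_q|\le C2^{-q}/\delta=C2^{-q/2}.$$
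It follows that $\|\tilde\Delta_q\psi\|_{L^1}\le C16^{-p}\|\phi\|_{C^1}$. By measure preservation,
$$\Big|\int\phi\;(\Delta_qf)\circ X_t^{-1}\Big|=\Big|\int\tilde\Delta_q\psi\;\Delta_qf\Big|\le C\,16^{-p}\|\phi\|_{C^1}\|\Delta_qf\|_\infty.\tag{7}$$

**Step 3: conclusion.** For $N\ge0$ we have
$$|\chi_N(z)|+|\nabla\chi_N(z)|\le C8^N(1+|z|)^{-3}.$$
A lattice partition of unity therefore writes $\chi_N(x-\cdot)=\sum_k\phi_k$, where each $\phi_k$ is supported in a unit ball and $\sum_k\|\phi_k\|_{C^1}\le C8^N$. Sum (7) over $k$ and use $8^N16^{-p}\le2^{-p}$. ∎

## 4. The global estimate and existence

**Proposition 6.** *Assume* (G). *Let $u$ be a regular solution with $\|u_0\|_\Gamma\le1$, and let $T\ge1$. Then*
$$\|S_N\omega(t)\|_\infty\le C\,\Gamma(N^2+CT^\kappa)\qquad(N\in\mathbb N_0,\ t\le T),$$
*where $C$ depends only on $C_\Gamma$ and $\theta$.*

*Proof.* Let $K\ge1$ be a constant to be chosen. For $L\ge1$, let $H(L)$ be the statement
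$$\|S_j\omega(t)\|_\infty\le K(j^2+L)^\theta\quad\text{for all }j\in\mathbb N_0,\ t\le T.$$
Since $\omega$ is bounded and $\theta>0$, $H(L)$ holds for all sufficiently large $L$.

Put $L_*=(KT/c_1)^\kappa$, where $c_1\in(0,\frac12)$ is a small absolute constant. In particular $L_*\ge4$. We claim that $H(L)$ implies $H(L/2)$ whenever $L\ge L_*$.

Assume $H(L)$ with $L\ge L_*$, and let $q\ge L$ be an integer. Since $1/\kappa=\frac12-2\theta$,
$$KTq^{2\theta}\le c_1\sqrt q.$$
Lemma 4 applies with $\Omega=KL^\theta$, and $1\le\Omega T\le c_1\sqrt q$. Thus on $[0,T]$,
$$\begin{aligned}
T\|u\|_\infty&\le e^{C\Omega T}\le e^{Cc_1\sqrt q},\\
T\|u-S_qu\|_\infty&\le Cc_1\,q\,2^{-q},\\
T(1+\|S_q\omega\|_\infty)&\le3KTq^{2\theta}\le3c_1\sqrt q.
\end{aligned}$$
For $c_1$ small enough, the hypotheses of Lemma 5 therefore hold for every integer $q\ge L$.

Given $N$, let $M=\lfloor N^2+L\rfloor$ and write
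$$\omega(t)=(S_M\omega_0)\circ X_t^{-1}+\sum_{q>M}(\Delta_q\omega_0)\circ X_t^{-1}.$$
The sum is finite. The first term has sup norm at most $\Gamma(M)$. Each $q>M$ satisfies $q\ge L$ and $\sqrt q\ge N$, and $\|\Delta_q\omega_0\|_\infty\le2\Gamma(q)$. Lemma 5 gives
$$\|S_N\omega(t)\|_\infty\le C\Gamma(M)+C\sum_{q\ge1}2^{-\sqrt q}\,\Gamma(q)\le C_2\,\Gamma(N^2+L).\tag{8}$$
Here $C_2$ depends only on $C_\Gamma$ and $\theta$. In particular it is independent of $K$.

By (G), the right side of (8) is at most $2C_2C_\Gamma(N^2+L/2)^\theta$. Choosing $K=\max(1,2C_2C_\Gamma)$ proves the claim.

Starting from $H(2^kL_*)$ with $k$ large, we descend to $H(L_*)$. Then (8) with $L=L_*$ is the desired estimate. ∎

### Proof of Theorem 1(i) and (iii)

Let $u^n$ be the regular solution with datum $S_nu_0$. We have $\|S_nu_0\|_\Gamma\le CA$. By the symmetry $u\mapsto a^{-1}u(t/a,x)$ and Proposition 6, each $u^n$ satisfies (2), with constants independent of $n$. Lemma 4 then bounds $u^n$ in $L^\infty(0,T;C^\alpha)$ for each $T$ and $\alpha<1$, in terms of $A,\Gamma,T,\alpha$ only.

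By (5), for every $k\in\mathbb N_0$,
$$\|u^n(t)-u^n(s)\|_\infty\le C_T\big(2^{-3k/4}+2^k|t-s|\big).$$
By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly on $[0,\infty)\times\mathbb R^2$ to a field $u$ with the same bounds. The kernel of $S_k\mathcal Q$ is integrable, so dominated convergence gives
$$S_ku(t)=S_ku_0-\int_0^tS_k\mathcal Q(u\otimes u)\,ds.$$
Letting $k\to\infty$ shows that $u$ is a bounded solution on every $[0,T]$.

Next, every bounded solution $u\in L^\infty(0,T;C^{3/4})$ satisfies (1) with equality. Writing $\delta_yu=u(\cdot-y)-u$, the identity of Constantin, E and Titi [CET] reads
$$\mathcal R_s:=S_su\otimes S_su-S_s(u\otimes u)=(S_su-u)\otimes(S_su-u)-\int\chi_s(y)\,\delta_yu\otimes\delta_yu\,dy.$$
So $\|\mathcal R_s\|_\infty\le C2^{-3s/2}$. Since $\mathcal R_s=S_{s+2}\mathcal R_s$, (5) gives
$$\partial_tS_su+\mathcal Q(S_su\otimes S_su)=\mathcal Q(\mathcal R_s),\qquad\|\mathcal Q(\mathcal R_s)\|_\infty\le C2^{-s/2}.\tag{9}$$
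Multiply by $\phi\,S_su$, integrate, and let $s\to\infty$. The pressure term converges by the second bound in (5). This proves (i).

For (iii), there is $m$, independent of $N$, $A$ and $t$, such that
$$N^2+C(1+At)^\kappa\le\max(2,N,At)^{2^m}.$$
Apply the inequality $\Gamma(s^2)\le C\Gamma(s)$ to (2) $m$ times. ∎

## 5. Uniqueness

We use the classical relative energy method in uniformly local form, with a smoothing scale that changes in time.

**Proposition 7.** *Let $u\in L^\infty(0,T;C^{3/4})$ be a bounded solution. Suppose that $\|\nabla S_su(t)\|_\infty\le\beta(s)$ for $t\le T$ and all large $s$, where $\beta$ is nondecreasing and*
$$1\le\beta(s)\le Cs^2,\qquad\int^\infty\frac{ds}{\beta(s)}=\infty.$$
*Then every dissipative bounded solution $v$ on $[0,T]$ with the same datum equals $u$.*

*Proof.* Replacing $\beta(s)$ by $\int_s^{s+1}\beta$, we may assume that $\beta$ is locally Lipschitz. For a constant $K$ chosen below, solve
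$$N'(t)=-K\beta(N(t)),\qquad N(0)=n.$$
Then $\int_{N(t)}^nds/\beta(s)=Kt$. Hence $N$ is defined on $[0,T]$ for large $n$, and $N(T)\to\infty$ as $n\to\infty$. The constants below may depend on $u$, $v$ and $T$, but not on $K$ or $n$.

Put $\bar u(t)=S_{N(t)}u(t)$. By (9),
$$\partial_t\bar u+\mathcal Q(\bar u\otimes\bar u)=g,\qquad g=\mathcal Q(\mathcal R_N)+N'\,(\partial_s\chi_s)|_{s=N}*u.$$
The kernel $\partial_s\chi_s$ is a rescaled Schwartz function with integral zero, so $\|\partial_s\chi_s*u\|_\infty\le C2^{-3s/4}$. Once $n$ is large in terms of $K$, we therefore have
$$\|g(t)\|_\infty\le C2^{-N(t)/2}.$$

Let $w=v-\bar u$, $P=\Pi(v\otimes v)$ and $\bar P=\Pi(\bar u\otimes\bar u)$. Since $\bar u$ is Lipschitz in space and time, the following identities hold in distributions:
$$\partial_t|\bar u|^2+\operatorname{div}\big((|\bar u|^2+2\bar P)\bar u\big)=2\bar u\cdot g,$$
$$\partial_t(v\cdot\bar u)+\operatorname{div}\big((v\cdot\bar u)v+P\bar u+\bar Pv\big)=v\cdot\big((w\cdot\nabla)\bar u+g\big).$$
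Test them with $\phi\ge0$ and integrate over $[0,t]$. Add the first to (1) and subtract twice the second. Using $\operatorname{div}(|\bar u|^2w)=2\bar u\cdot(w\cdot\nabla)\bar u$, we obtain
$$\int\phi|w(t)|^2\le\int\phi|w(0)|^2+\int_0^t\!\!\int\Big[\big(|w|^2v+2(P-\bar P)w\big)\cdot\nabla\phi-2\phi\,w\cdot\big((w\cdot\nabla)\bar u+g\big)\Big].$$

Take $\phi=\zeta(\cdot-y)$ and set
$$\mathcal E(t)=\sup_y\int\zeta(\cdot-y)|w(t)|^2\asymp\|w(t)\|_{\rm ul}^2.$$
We have $P-\bar P=\Pi(w\otimes v+\bar u\otimes w)$. Additive constants in the pressure do not contribute, because $\operatorname{div}w=0$. By (5), the pressure term is therefore at most $C\mathcal E$. Also $\mathcal E(0)\le C2^{-n}$. Hence
$$\mathcal E(t)\le C2^{-n}+\int_0^t\Big(C_3\,\beta(N(s))\,\mathcal E(s)+C2^{-N(s)}\Big)ds.$$

Choose $K=C_3/\log2$. Then $\exp\int_s^tC_3\beta(N)=2^{N(s)-N(t)}$, and Grönwall's lemma gives
$$\mathcal E(t)\le C(1+T)\,2^{-N(t)}.$$
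As $n\to\infty$, the right side tends to zero and $\bar u\to u$ uniformly. Thus $v=u$. ∎

### Proof of Theorem 1(ii)

For $s\ge1$ put $N=\lceil s\rceil+1$. Then $S_s=S_sS_N$, and (4) gives
$$\|\nabla S_su\|_\infty\le C\|u\|_\infty+C\sum_{j\le N}\|\Delta_j\omega\|_\infty.\tag{10}$$
By (2), for $t\le T$ and large $s$, this is at most $\beta(s)=C_T\,s\,\Gamma(s^3)$. Condition (G) gives $\beta(s)\le Cs^2$. Condition (O) and the substitution $\sigma=s^3$ give $\int^\infty ds/\beta=\infty$. Proposition 7 now yields uniqueness.

For continuity, take a sequence of data that is bounded in $Y_\Gamma$ and converges locally uniformly. By the compactness argument of Section 4, every subsequence of the solutions has a further subsequence converging locally uniformly to a bounded solution in $L^\infty(0,T;C^{3/4})$. That limit is dissipative, so it is the unique solution with the limiting datum. ∎

### Proof of Corollary 2

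The inequality $\Gamma(s^2)\le C\Gamma(s)$ bounds $\Gamma$ by a power of the logarithm, so (G) holds.

If $f\in L^{p_0}\cap L^{p_1}$, then $\mathcal K*f\in L^r\cap L^\infty$ with $1/r=1/p_0-1/2$. In particular,
$$\|S_{-k}(\mathcal K*f)\|_\infty\to0\qquad(k\to\infty).\tag{11}$$
Thus $u_0=\mathcal K*\omega_0$ belongs to $Y_\Gamma$. Let $u$ be the solution given by Theorem 1.

The approximations satisfy $\|\omega^n(t)\|_{L^{p_i}}=\|S_n\omega_0\|_{L^{p_i}}$, so $\omega\in L^\infty([0,\infty);L^{p_0}\cap L^{p_1})$. Part (iii) gives
$$\sum_{j\le N}\|\Delta_j\omega(t)\|_\infty\le C_T(N+2)\Gamma(N)\qquad(t\le T).$$
The field $u(t)-\mathcal K*\omega(t)$ is bounded and harmonic, hence constant. By (5), $S_{-k}(u(t)-u_0)\to0$ uniformly. Together with (11), this shows that the constant is zero. Taking the curl of (E) gives the vorticity equation.

Now let $\tilde\omega\in L^\infty(0,T;L^{p_0}\cap L^{p_1})$ be any weak solution with datum $\omega_0$, taken weakly continuous in time. Put $v=\mathcal K*\tilde\omega$. The tempered distribution
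$$z=v(t)-u_0+\int_0^t\mathcal Q(v\otimes v)\,ds$$
has zero divergence and zero curl, so it is a polynomial. Hence $z=S_{-k}z$, which tends to zero by (5) and (11). So $v$ is a bounded solution.

By Calderón–Zygmund theory, $\nabla v$, $(v\cdot\nabla)v$ and $\nabla P$ belong to $L^\infty(0,T;L^{p_1})$, and so does $\partial_tv$. The chain rule gives equality in (1). Theorem 1(ii) implies $v=u$. ∎

## 6. Beyond the Osgood condition: proof of Theorem 3

By scaling, take $A=1$. Summing (3) over dyadic ranges gives $\|u_0\|_\Gamma\le C$ for $\Gamma(s)=\log^2(e+s)$.

We first prove the estimate for the regular approximations $u^n$, with absolute constants, and drop the index $n$. Their data satisfy (3) up to an absolute factor. Proposition 6 and Lemma 4 give, for $t\le1$ and $M\in\mathbb N_0$,
$$\|u\|_\infty\le C,\qquad\|u-S_Mu\|_\infty\le C2^{-M/2}.\tag{12}$$
Put
$$f_q=\Delta_q\omega_0,\qquad a_q=\|f_q\|_\infty,\qquad b_M(t)=\sum_{j\le M}\|\Delta_j\omega(t)\|_\infty,\qquad V_M(t)=1+\int_0^tb_M .$$

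**Step 1: Vishik's estimate with a truncated velocity.** We claim that for $t\le1$ and $j,q\ge0$,
$$\|\Delta_j(f_q\circ X_t^{-1})\|_\infty\le Ca_q\min\big\{1,\ 2^{-|j-q|}e^{CV_M(t)}\big\},\qquad M=4\max(j,q).\tag{13}$$
The bound by $Ca_q$ is immediate.

Let $Z_t$ be the flow of $S_Mu$. By (4) and (12), $\int_0^t\|\nabla S_Mu\|_\infty\le CV_M(t)$. Thus $Z_t$ and $Z_t^{-1}$ have Lipschitz constant at most $e^{CV_M}$. Grönwall's lemma along backward trajectories gives
$$\|X_t^{-1}-Z_t^{-1}\|_\infty\le C2^{-M/2}e^{CV_M}.$$
Since $\|\nabla f_q\|_\infty\le C2^qa_q$ and $q-M/2\le-|j-q|$,
$$\|f_q\circ X_t^{-1}-f_q\circ Z_t^{-1}\|_\infty\le Ca_q2^{-|j-q|}e^{CV_M}.$$

It remains to prove the same bound for $\Delta_j(f_q\circ Z_t^{-1})$. We argue as in [V1, R].

- If $j=q$, the bound is trivial.
- If $j>q$, use $\|\Delta_jF\|_\infty\le C2^{-j}\|\nabla F\|_\infty$ and the chain rule.
- If $j<q$, write $f_q=\operatorname{div}F_q$ with $\|F_q\|_\infty\le C2^{-q}a_q$. Let $\varphi_j$ be the kernel of $\Delta_j$. Measure preservation and integration by parts give
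$$|\Delta_j(f_q\circ Z_t^{-1})(x)|=\Big|\int\nabla_a\big[\varphi_j(x-Z_t(a))\big]\cdot F_q(a)\,da\Big|\le C2^{j-q}e^{CV_M}a_q.$$

This proves (13).

**Step 2: summing the blocks.** Suppose that at some time $t\le1$, for some $\lambda\in[\frac14,\frac12]$,
$$V_M(t)\le2(M+2)^\lambda\quad\text{for all }M.\tag{14}$$
Since $\max(j,q)\le q+|j-q|$, we have
$$V_{4\max(j,q)}(t)\le C(q+2)^\lambda+C|j-q|^{1/2}.$$
So (13) gives
$$\|\Delta_j(f_q\circ X_t^{-1})\|_\infty\le Ca_q\min\big\{1,\ 2^{C(q+2)^\lambda-|j-q|/2}\big\}.$$
The sum of the right side over all $j$ is at most $Ca_q(q+2)^\lambda$. If $q>2N$, its sum over $j\le N$ is at most $Ca_q2^{C\sqrt{q+2}-q/4}$, which is summable in $q$. Hence
$$b_N(t)\le C+C\sum_{q\le2N}a_q(q+2)^\lambda\le C_4(N+2)^\lambda\log(N+2).\tag{15}$$
In the last step we applied (3) on dyadic ranges of $q$ and used $\lambda\ge\frac14$. The constant $C_4\ge1$ is absolute.

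**Step 3: a growing exponent absorbs the logarithm.** Let
$$\lambda(t)=\tfrac14+2C_4t,\qquad0\le t\le c:=\frac1{8C_4},$$
and put $\rho(t)=\sup_MV_M(t)(M+2)^{-\lambda(t)}$.

The vorticity of a regular solution is Hölder continuous, so $b_M(t)$ is bounded uniformly in $M$ and $t\le1$. Hence $\rho$ is continuous. Also $\rho(0)\le1$.

If $\rho\le2$ on $[0,t]$, then (15) gives
$$V_N(t)\le1+C_4\int_0^t(N+2)^{\lambda(s)}\log(N+2)\,ds\le1+\tfrac12(N+2)^{\lambda(t)},$$
so $\rho(t)\le\frac32$. By continuity, $\rho\le2$ on all of $[0,c]$. Then (15) yields
$$b_N(t)\le C_4\sqrt{N+2}\,\log(N+2)\qquad(t\le c).$$

This bound passes to the limit solution of Theorem 1(i), which is dissipative. By (10), that solution satisfies the hypotheses of Proposition 7 on $[0,c]$ with $\beta(s)=Cs$. It is therefore the only dissipative bounded solution on $[0,c]$. ∎
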